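\documentclass[onecolumn]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title{Naked singularities in higher dimensional fluid collapse for every subluminal linear equation of state}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the spherical collapse of a perfect fluid with $p=(\gamma-1)\rho$ in $D=n+2$ dimensions. For every $D\ge4$ and every $1<\gamma<2$ we prove that smooth, untrapped, asymptotically flat data can develop a strong curvature singularity which is visible from infinity. Thus there is no dimension above which smoothness of the data forces a black hole. The solutions are not self-similar, and their central density can be prescribed as a function of time within a wide class. It can diverge arbitrarily fast, and the times at which the centre is singular can form any closed set. The inner region can also become exactly static in finite time, leaving a timelike naked singularity.
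\end{abstract}

\maketitle

\section{Introduction}

The singularity theorems [1] show that gravitational collapse produces singularities, and the cosmic censorship conjecture [2] asks whether a distant observer can see them. For dust the answer is known to depend on the dimension. Smooth data give naked singularities in four dimensions [3], whereas marginally bound dust with smooth data gives a black hole in six or more dimensions [4,5].

It is natural to ask how pressure moves this critical dimension. Following Dadhich, Ghosh and Deshkar [6], Chakraborty, Chakraborty and Debnath [7] considered an $(n+2)$ dimensional Szekeres model with radial pressure $p_r=(\gamma-1)\rho$ and no tangential pressure. For a particular family of solutions they argued that the end state depends only on $n+\gamma$. They also concluded that it is a black hole whenever $n+\gamma>4$ and the data have no first order terms at the centre. For $1<\gamma<2$ this would suggest that smooth data are censored in every $D\ge5$.

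For a perfect fluid, Ori and Piran [8] and Foglizzo and Henriksen [9] found self-similar naked singularities numerically. Guo, Had\v zi\'c and Jang [10] proved that naked singularities form from smooth asymptotically flat data when $D=4$ and $\gamma-1$ is sufficiently small. This is the closest rigorous result known to us. In higher dimensions self-similar solutions have been obtained numerically [11,12], and recently by matched asymptotics at large $D$ [13]. Other works give conditions for visibility under assumptions on the form of the solution [14]. Collapse models with other matter have produced timelike singularities [15], and static singular configurations as limits at infinite time [16]. We know of no existence proof for $D\ge5$ with $1<\gamma<2$.

In this work we give such a proof for all $D\ge4$ and all $1<\gamma<2$. We take any function $\ell(t)\ge0$ whose positive powers are all smooth with bounded derivatives, and construct a solution with central density $\ell(t)^{-2}$ (Theorem 1). The centre is singular exactly where $\ell=0$. Every singular point is locally naked, and the first one can be made visible from null infinity (Theorem 2). The singularity is strong in the sense of Tipler (Theorem 3).

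The solution is close to a static star whose core radius $\ell(t)$ shrinks to zero. Blow-up by concentration of a static solution is familiar for wave and Schr\"odinger equations [17], and Sandine [18] matched a static core to the singular isothermal sphere to obtain Newtonian self-similar solutions. We evolve the equations in the radius instead of the time, a device used in the control theory of hyperbolic systems [19]. We start at the centre by the Fuchsian method of correcting a formal solution [20]. In this way no sonic point has to be crossed and no stability property of the star is needed.

\section{Higher Dimensional Fluid Model}

In the model of [7] the flow lines are geodesics and the tangential pressure vanishes. Momentum balance then makes $p_r$ proportional to $R^{-n}$ on each time slice (Eq.~(6) of [7]), so a non-zero radial pressure is unbounded at the centre from the start. If the pressure is isotropic instead, geodesic flow forbids a pressure gradient. To combine a regular centre, an inhomogeneous density and the equation of state $p=(\gamma-1)\rho$, we must let the fluid accelerate. We do so in spherical symmetry.

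Throughout, $n\ge2$ and $1<\gamma<2$, and
\[
k=\gamma-1\in(0,1),\qquad \epsilon=\frac{2-\gamma}{\gamma}=1-\frac{2k}{\gamma}\in(0,1).
\]
Constants may depend on $n$, $\gamma$ and the function $\ell$. We write $f\asymp g$ when $f/g$ lies between two positive constants.

\subsection{Field equations}

The metric and the field equations are
\begin{equation}\label{metric}
ds^2=-\alpha^2dt^2+\frac{dR^2}{h}+R^2d\Omega_n^2,\qquad h=1-\mu,\qquad G_{ab}=\rho\,(\gamma U_aU_b+kg_{ab}).
\end{equation}
With $e_0=\alpha^{-1}\partial_t$ and $e_1=\sqrt h\,\partial_R$, the fluid velocity is $U=\cosh\theta\,e_0+\sinh\theta\,e_1$. Put
\begin{gather*}
v=\tanh\theta,\quad \psi=\frac{\ln\rho}{\gamma},\quad \eta=\frac2nR^2\rho,\quad \sigma=\frac{R}{\alpha\sqrt h},\quad \cT=\sigma\partial_t,\quad \cD=R\partial_R,\\
\cE=\eta(\cosh^2\theta+k\sinh^2\theta),\qquad \cJ=\gamma\eta\sinh\theta\cosh\theta,\\
a=n+\frac{(n-1)\mu-\eta}{2h},\qquad b=\frac{(n-1)\mu+k\eta}{2h},\qquad \Lambda=n+1-a-b .
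\end{gather*}
The Einstein equations in the $(t,R)$ plane are
\begin{equation}\label{ein}
\cD\mu=\cE-(n-1)\mu,\qquad \cD\ln\sigma=\Lambda,
\end{equation}
\begin{equation}\label{con}
\cC:=\cT\mu+\cJ=0 .
\end{equation}
The equation for $\sigma$ combines the one for $\mu$ with $2h\,\cD\ln\alpha=(n-1)\mu+\cE-(1-k)\eta$.

The Euler equations are $U(\psi)+\nabla\cdot U=0$ and $\nabla_UU=-k(\nabla\psi+U(\psi)U)$. We insert $\nabla_{e_0}e_0=e_1(\ln\alpha)e_1$ and $\nabla_{e_1}e_0=-\frac12e_0(\ln h)e_1$, and eliminate these two coefficients by the Einstein equations. This gives
\begin{equation}\label{eul}
\begin{aligned}
(\cT+v\cD)\psi+(v\cT+\cD)\theta+va&=0,\\
k(v\cT+\cD)\psi+(\cT+v\cD)\theta+b&=0 .
\end{aligned}
\end{equation}
In terms of $r_\pm=\theta\pm\sqrt k\,\psi$ they read
\begin{equation}\label{riem}
(1\pm\sqrt k\,v)\,\cT r_\pm+(v\pm\sqrt k)\,\cD r_\pm+b\pm\sqrt k\,va=0 .
\end{equation}
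The angular Einstein equations follow from (\ref{ein})--(\ref{eul}) by the Bianchi identity, since $dR\neq0$.

Multiplying the two equations (\ref{eul}) by $\gamma\eta\cosh^2\theta$ and $\cJ$ respectively and adding, we get
\begin{equation}\label{energy}
\cT\cE+\cD\cJ+(n-1-\Lambda)\cJ=0 .
\end{equation}
By (\ref{ein}) we have $[\cD,\cT]=\Lambda\cT$. Hence (\ref{ein}) and (\ref{eul}) alone imply $\cD\cC=-(n-1-\Lambda)\cC$, that is,
\begin{equation}\label{prop}
\partial_R\left(R^{n-1}\cC/\sigma\right)=0 .
\end{equation}

We regard (\ref{ein}) and (\ref{eul}) as an evolution system in $R$ for
\[
W=(\chi,\theta,\mu,\zeta),\qquad \chi=\ln\eta,\qquad\zeta=\ln\sigma .
\]
For $|v|<\sqrt k$ it has the form
\begin{equation}\label{sys}
P[W]:=\cD W+e^{\zeta}B(\theta)\,\partial_tW-F(W)=0,
\end{equation}
\[
F=\left(2+\gamma\frac{v^2a-b}{k-v^2},\ \ \frac{v(b-ka)}{k-v^2},\ \ \cE-(n-1)\mu,\ \ \Lambda\right).
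\]
By (\ref{riem}), $B$ is diagonal in the variables $(\theta\pm\sqrt k\chi/\gamma,\mu,\zeta)$, with entries $(1\pm\sqrt kv)/(v\pm\sqrt k)$, $0$, $0$. The function $F$ does not depend on $\zeta$, and it is smooth in $(\eta,\theta,\mu)$ down to $\eta=0$. Therefore $F$, $B$ and all their $W$-derivatives are bounded on any set
\[
\mathcal K=\{\eta\le\eta_1,\ |v|\le\sqrt k/2,\ -1\le\mu\le\mu_1\},\qquad \mu_1<1 .
\]

\subsection{Static solutions}

Equation (\ref{sys}) has the well known singular static solution [21]
\begin{equation}\label{sing}
W_*(R)=(\ln\eta_*,\,0,\,\mu_*,\,\epsilon\ln R),\qquad
\mu_*=1-h_*=\frac{4k}{4k+(n-1)\gamma^2},\qquad \eta_*=(n-1)\mu_* .
\end{equation}
On it $a=n$, $b=2k/\gamma$ and $\Lambda=\epsilon$. The radial part of its metric is conformal to $-dt^2+dx^2$ with $x=R^\epsilon/\epsilon$, so its singularity at $R=0$ is timelike. Regular static stars approach $W_*$ at large radius [21]. We need this fact in the following form, where $y$ is the radius and $\cD=y\partial_y$.

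\begin{lemma}
There is a static solution $\bar W(y)$, $0<y<\infty$, with a regular centre and density $\bar\rho(0)=1$, whose values $(\bar\eta,\bar\mu)$ stay in a compact subset of $\{\eta\ge0,\ 0\le\mu<1\}$. For some $\beta>0$ the difference $w=\bar W-W_*$ satisfies
\begin{equation}\label{wdec}
|\cD^jw|\le C_jy^{-\beta}\quad(y\ge1,\ j\ge0),\qquad |\cD^jw|\le C_j\quad(y\le1,\ j\ge1).
\end{equation}
The propagators of $\cD V=F'(\bar W)V$ and of $\cD V=F'(W_*)V$ from $y'$ to $y\ge y'$ are bounded by $C_\delta(y/y')^\delta$ for every $\delta>0$.
\end{lemma}

\begin{proof}
Near $y=0$ take the usual power series solution with $\theta=0$. The functions $\bar\eta/y^2$, $\bar\mu/y^2$ and $\bar\sigma/y$ are smooth, even and positive. The equation for $\mu$ keeps $\bar\mu>0$.

With $\kappa=2+\gamma(n-1)/(2k)$, the static equations can be written as
\[
h\,\cD\ln h=-(n-1)(h-h_*)-(\eta-\eta_*),\qquad h\,\cD\ln\eta=\kappa(h-h_*)-\frac\gamma2(\eta-\eta_*).
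\]
This is a Lotka--Volterra system. Its standard Lyapunov function $\Phi=\kappa(h-h_*\ln h)+\eta-\eta_*\ln\eta$ is proper on $h,\eta>0$ and obeys
\[
h\,\cD\Phi=-\kappa(n-1)(h-h_*)^2-\frac\gamma2(\eta-\eta_*)^2 .
\]
So the solution exists for all $y$ and $(h,\eta)\to(h_*,\eta_*)$.

At $\theta=0$ the matrix $F'$ is block triangular. Its eigenvalues are $0$ (from $\zeta$), $b/k-a$ (from $\theta$), and those of the $(\chi,\mu)$ block
\[
\begin{pmatrix}-\gamma\eta/(2h)&\ -\gamma(n-1+k\eta)/(2kh^2)\\ \eta&-(n-1)\end{pmatrix}.
\]
At $W_*$ this block has negative trace and positive determinant, so the convergence is exponential in $\ln y$. Thus $\cD\bar\zeta-\epsilon=O(y^{-\beta})$, and we fix the additive constant in $\bar\zeta$ by $\bar\zeta-\epsilon\ln y\to0$. Differentiating the equations gives (\ref{wdec}).

At $W_*$ we also have $b/k-a=2/\gamma-n<0$. As $y\to0$, $F'(\bar W)$ tends to a matrix $A_0$ with eigenvalues $0,0,-n,-(n-1)$. Both limiting matrices therefore have their spectrum in ${\rm Re}\le0$, and each has logarithmic norm less than $\delta/2$ in a suitable norm. Use these two norms for small and for large $y$. The compact interval in between contributes only a constant factor.
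\end{proof}

\subsection{Collapsing solutions}

Call a function $\ell:\mathbb R\to[0,\infty)$ \emph{admissible} if, for every $\delta>0$, $\ell^\delta$ is smooth and is bounded together with each of its derivatives. Let $Z$ be its zero set. Since $\ln\ell=\delta^{-1}\ln\ell^\delta$, and since $\ell^\delta$ has a minimum at each point of $Z$, we have for all $\delta>0$ and $j\ge1$
\begin{equation}\label{adm}
|\partial_t^j\ln\ell|\le C_{j\delta}\,\ell^{-\delta}\quad\text{off }Z,\qquad \ell^\delta\le C_\delta\,{\rm dist}(t,Z)^2 .
\end{equation}
For example, $\ell=e^{-1/f}$ is admissible whenever $f\ge0$ is smooth and bounded with bounded derivatives. So $Z$ can be any closed set, and $\ell$ can tend to zero as rapidly as we please.

As a first approximation we take the static star of core radius $\ell(t)$:
\begin{equation}\label{W0}
W_0(t,R)=W_*(R)+w\big(R/\ell(t)\big),\qquad w(\infty):=0 .
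\end{equation}
Off $Z$ this equals $\bar W(R/\ell)+(0,0,0,\epsilon\ln\ell)$. Hence $\cD W_0=F(W_0)$ for every $t$, and
\begin{equation}\label{size}
\eta_0\asymp\frac{R^2}{(R+\ell)^2},\qquad \sigma_0\asymp R\,(R+\ell)^{\epsilon-1},\qquad cR\le\sigma_0\le CR^\epsilon\quad(R\le1).
\end{equation}
Fix $\mathcal K$ and $c_*>0$ so that $W_0+V\in\mathcal K$ whenever $|V|\le2c_*$.

Let $\cA^m$ be the space of smooth functions on $t\in\mathbb R$, $0<R\le1$ (or $0<R\le R_0$) such that
\[
|\cD^i\partial_t^jf|\le C_{ij\delta}R^{m-\delta}\qquad\text{for all }i,j\ge0,\ \delta>0 .
\]
The bounds are uniform in $t$, and $\cA^m\cA^{m'}\subset\cA^{m+m'}$.

\begin{lemma}
$W_0$ is smooth for $R>0$. Moreover $\cD W_0,\partial_tW_0\in\cA^0$ and $\sigma_0,P[W_0]\in\cA^\epsilon$. For $m>0$ the operator $\cD-F'(W_0)$ has a right inverse $S:\cA^m\to\cA^m$ which acts separately at each $t$.
\end{lemma}

\begin{proof}
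Off $Z$, a derivative of $w(R/\ell)$ of positive order is a sum of terms $(\cD^iw)(R/\ell)$, $i\ge1$, multiplied by derivatives of $\ln\ell$. By (\ref{wdec}) and (\ref{adm}), for $0<\delta<\beta$ it is bounded by
\[
C\ell^{-\delta}\min\{1,(\ell/R)^\beta\}\le CR^{-\delta}.
\]
For $R$ bounded away from zero, the same bound and (\ref{adm}) show that $w(R/\ell)$ and all its derivatives are $O({\rm dist}(t,Z)^2)$. The extension by zero to $Z$ is therefore smooth, and $\cD W_0,\partial_tW_0\in\cA^0$. With (\ref{size}) this gives $\sigma_0\in\cA^\epsilon$, and so $P[W_0]=\sigma_0B(0)\partial_tW_0\in\cA^\epsilon$.

Let $\cG(t;R,R')$ be the propagator of $\cD V=F'(W_0)V$. By Lemma 1, $|\cG|\le C_\delta R'^{-\delta}$ for $R'\le R\le1$, uniformly in $t$. We have $F'(W_0)\in\cA^0$ and
\[
\partial_t\cG(t;R,R')=\int_{R'}^R\cG(t;R,s)\,\partial_t[F'(W_0)](t,s)\,\cG(t;s,R')\,\frac{ds}{s}.
\]
By induction $|\partial_t^j\cG|\le C_{j\delta}R'^{-\delta}$ for all $j$ and $\delta>0$. Define
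\[
Sf=\int_0^R\cG(t;R,R')f(t,R')\,\frac{dR'}{R'} .
\]
For $f\in\cA^m$ with $m>0$, all $t$-derivatives of $Sf$ are $O(R^{m-\delta})$. The $\cD$-derivatives are bounded by using the equation.
\end{proof}

The error of $W_0$ is thus small near $R=0$, uniformly through the singular times. This is where $\gamma<2$, that is $\epsilon>0$, is used. We now remove the error.

\begin{lemma}
For some $R_0\in(0,1]$, the system (\ref{ein})--(\ref{eul}) has a solution $W$ on $\mathbb R\times(0,R_0]$ with $W-W_0\in\cA^\epsilon$ and $|W-W_0|\le2c_*$. If $\ell=0$ for $t\ge0$, then $W=W_*$ in a region $t\ge CR^\epsilon$.
\end{lemma}

\begin{proof}
\emph{Step 1: a solution to infinite order.} Let $\varphi$ be a cut-off function equal to $1$ near $0$. Define inductively
\[
V_{j+1}=-\varphi(R/r_{j+1})\,SP[W_j],\qquad W_{j+1}=W_j+V_{j+1}.
\]
Suppose that $W_j-W_0\in\cA^\epsilon$ and $P[W_j]\in\cA^{(j+1)\epsilon}$, which is true for $j=0$. Then $V_{j+1}\in\cA^{(j+1)\epsilon}$. The $\cD$-derivatives of $\varphi(R/r)$ are bounded uniformly in $r$. So we can choose each $r_j$ small enough that all derivatives $\cD^i\partial_t^{i'}V_j$ with $i+i'\le j$ are at most $2^{-j}c_*R^{(j-1/2)\epsilon}$. In particular every $W_j$ takes values in $\mathcal K$.

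On the segment from $W_j$ to $W_{j+1}$, both $F'(W)-F'(W_0)$ and $e^\zeta$ belong to $\cA^\epsilon$. Taylor's formula gives
\[
P[W_{j+1}]=P[W_j]+(\cD-F'(W_0))V_{j+1}\quad\text{modulo }\cA^{(j+2)\epsilon}.
\]
The two terms on the right cancel near $R=0$. Hence $P[W_{j+1}]\in\cA^{(j+2)\epsilon}$, and the induction continues.

By the choice of $r_j$, the series $\hat W=W_0+\sum_jV_j$ converges, $|\hat W-W_0|\le c_*$, and $\hat W-W_j\in\cA^{(j+1)\epsilon}$. Therefore $P[\hat W]\in\cA^m$ for every $m$.

\emph{Step 2: an exact solution.} For $W=\hat W+V$, equation (\ref{sys}) becomes
\begin{equation}\label{rem}
\cD V+\Gamma(t,R,V)\,\partial_tV=H(t,R,V)\,V-P[\hat W],
\end{equation}
where $\Gamma$ is $e^\zeta B$ evaluated at $\hat W+V$, and
\[
HV=F(\hat W+V)-F(\hat W)-[\Gamma(t,R,V)-\Gamma(t,R,0)]\,\partial_t\hat W .
\]
For $|V|\le c_*$, the matrix $\Gamma$ and all its derivatives with respect to $(t,\ln R,V)$ are $O(R^{\epsilon/2})$. The matrix $H$, defined by the integral form of the mean value theorem, is bounded together with its $V$-derivatives, and all its other derivatives are $O(R^{-1})$.

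We use the classical theorem on diagonal quasilinear hyperbolic systems in two variables [22]. If the coefficients and data are smooth with bounded derivatives, there is a unique local smooth solution. It continues as long as it stays in a compact part of the domain of the coefficients and its first derivative stays bounded.

For small $r>0$, solve (\ref{rem}) towards increasing $R$ with $V=0$ at $R=r$. Consider an interval $[r,R]$ on which $|V|+|\partial_tV|\le c_*$. Differentiating $j$ times in $t$ gives
\[
(\cD+\Gamma\partial_t)\,\partial_t^jV=H_j\,\partial_t^jV+g_j,\qquad |H_j|\le K_j ,
\]
with $K_j$ independent of $r$. Here $g_j$ is the sum of $-\partial_t^jP[\hat W]$ and of terms with coefficients $O(R^{-1})$ that contain only $V,\dots,\partial_t^{j-1}V$, and at least one such factor. We integrate along the characteristics in the diagonal variables and apply Gronwall's inequality:
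\[
\sup_t|\partial_t^jV(t,R)|\le\int_r^R\Big(\frac R{R'}\Big)^{K_j}\sup_t|g_j(t,R')|\,\frac{dR'}{R'} .
\]
If $|g_j|\le CR^m$ with $m>K_j$, the right side is at most $CR^m/(m-K_j)$. Induction on $j$ therefore yields
\begin{equation}\label{flat}
|\partial_t^jV|\le C_{jm}R^m\qquad\text{for all }j,m,
\end{equation}
with constants independent of $r$.

Choose $R_0\le1$ with $(C_{01}+C_{11})R_0<c_*$. Then (\ref{flat}) strictly improves the assumed bound, so the solution exists up to $R_0$. The equation gives bounds like (\ref{flat}) for the $\cD$-derivatives. By the Arzel\`a--Ascoli theorem, a sequence of these solutions with $r\to0$ converges locally with all derivatives. The limit solves (\ref{rem}) and lies in every $\cA^m$.

\emph{Step 3: the constraint.} We have $\partial_t\mu\in\cA^0$, $\cJ\in\cA^\epsilon$ and $\sigma\ge cR$. Since $n\ge2$,
\[
R^{n-1}\cC/\sigma=R^{n-1}(\partial_t\mu+\cJ/\sigma)\to0\qquad(R\to0).
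\]
By (\ref{prop}), $\cC=0$.

Finally, suppose that $\ell=0$ for $t\ge0$. In that region $P[W_0]=0$, so every $V_j$ vanishes, $\hat W=W_*$, and (\ref{rem}) has no source. The characteristics satisfy $|dt/dR|\le CR^{\epsilon-1}$. By the domain of dependence property, $V=0$ in a region $t\ge CR^\epsilon$ that does not depend on $r$.
\end{proof}

It remains to check that the centre is regular when $\ell>0$. Let $\Pi={\rm diag}(1,-1,1,1)$. Call $V$ \emph{symmetric} if $V(t,-R)=\Pi V(t,R)$.

\begin{lemma}
For $t\notin Z$, the difference $V=W-W_0$ extends to a smooth symmetric function across $R=0$, and $V(t,0)=0$.
\end{lemma}

\begin{proof}
Restrict $t$ to a compact interval on which $\ell>0$, and take $R$ small. There $\eta_0$, $\mu_0$ and $\partial_tW_0$ are smooth and even in $R$, while $\sigma_0$ is smooth and odd. Write (\ref{sys}) as
\[
(\cD-A_0)V=\cN(t,R,V,\partial_tV):=F(W_0+V)-F(W_0)-A_0V-e^\zeta B\,\partial_t(W_0+V).
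\]
The function $\cN$ is smooth across $R=0$. At $R=0$ it does not depend on $\partial_tV$, and it vanishes to second order in $V$. It maps symmetric functions to symmetric functions, because $F(\Pi W)=\Pi F(W)$ and $B(-\theta)\Pi=-\Pi B(\theta)$.

Since $V\in\cA^\epsilon$ and the eigenvalues of $A_0$ are non-positive, we have $V=S_0\cN$, where
\[
S_0f=\int_0^1s^{-A_0}f(t,sR)\,\frac{ds}s .
\]
This operator preserves each $\cA^m$ with $m>0$. It also preserves the class $\mathcal Q$ of smooth symmetric functions that vanish at $R=0$.

Suppose that $V-Q\in\cA^m$ for some $Q\in\mathcal Q$. This holds for $Q=0$ and $m=\epsilon$. The derivatives of $\cN$ in its last two arguments are $O(|R|+|V|)$, so $\cN[V]-\cN[Q]\in\cA^{m+\epsilon}$. Hence
\[
V-S_0\cN[Q]\in\cA^{m+\epsilon},\qquad S_0\cN[Q]\in\mathcal Q .
\]
By induction, $V\in\mathcal Q+\cA^m$ for every $m$. The symmetric extension of an element of $\cA^m$ is $C^j$ for $j<m$, which proves the lemma.
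\end{proof}

It follows that, off $Z$, the functions $\rho$, $\alpha$, $\mu/R^2$ and $\theta/R$ are smooth and even in $R$, with $\rho,\alpha>0$. So the metric and the fluid are smooth at the centre in Cartesian coordinates. The values of $\rho$ and $\alpha$ at the centre are those of $W_0$. Together with (\ref{size}), Lemmas 3 and 4 prove the following theorem.

\begin{theorem}
Let $n\ge2$ and $1<\gamma<2$, and let $\ell$ be admissible with zero set $Z$. For some $R_0>0$ the equations (\ref{metric}) have a solution on $t\in\mathbb R$, $0\le R\le R_0$, which is smooth except at the points $R=0$, $t\in Z$. It has these properties.

(i) For $t\notin Z$, with a constant $c_0>0$,
\[
\rho(t,0)=\ell^{-2},\qquad \alpha(t,0)=c_0\ell^{1-\epsilon},\qquad \rho=\ell^{-2}\bar\rho(R/\ell)\,[1+O(R^{\epsilon/2})].
\]

(ii) Everywhere $\rho\asymp(R+\ell)^{-2}$. Thus ${\rm Ric}_{ab}{\rm Ric}^{ab}$, a positive multiple of $\rho^2$, diverges exactly at $R=0$, $t\in Z$.

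(iii) The function $h$ has a positive lower bound, so no sphere of symmetry is trapped.

(iv) If $\ell=0$ for $t\ge0$, the solution equals the static singular solution (\ref{sing}) in a region $t\ge CR^\epsilon$.
\end{theorem}

At any fixed $R>0$ we have $\alpha\asymp1$. So $t$ is comparable to the proper time of an observer at that radius, and the freedom in the rate of blow-up is not a coordinate effect.

\section{Geodesics and the nature of the singularity}

Outgoing radial null geodesics satisfy $dt/dR=\sigma/R$. Since $\sigma\in\cA^\epsilon$, the right side and all its $t$-derivatives are bounded by multiples of the integrable function $R^{\epsilon/2-1}$. Hence for each $u\in\mathbb R$ there is exactly one solution $t(u,R)$ with $t(u,0)=u$. It reaches $R=R_0$ and satisfies
\begin{equation}\label{ray}
|t(u,R)-u|\le CR^\epsilon,\qquad \partial_ut=\exp\int_0^R\partial_t\sigma\,\frac{dR'}{R'}\asymp1 .
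\end{equation}
Taking $u\in Z$ shows that every singular point is locally naked.

To study visibility from infinity we use the coordinates $(u,R)$. With $N=\alpha\,\partial_ut/\sqrt h$,
\[
ds^2=-hN^2du^2-2N\,du\,dR+R^2d\Omega_n^2,\qquad \cT=\frac R{Nh}\partial_u,\qquad \cL:=\cD+\cT=R\partial_R\big|_u .
\]
The second equation of (\ref{ein}) says that $[\cL,\cT]=\Lambda\cT$, that is, $\cL\ln(R/Nh)=\Lambda$. Given (\ref{con}), the two equations (\ref{ein}) are therefore equivalent to
\begin{equation}\label{bondi}
\cL\mu=\cE-\cJ-(n-1)\mu,\qquad \cL\ln N=\frac{\gamma\eta e^{-2\theta}}{2h}.
\end{equation}
Conversely, (\ref{eul}) and (\ref{bondi}) imply (\ref{energy}) and $[\cL,\cT]=\Lambda\cT$, and hence
\begin{equation}\label{prop2}
\cL\cC=-(n-1-\Lambda)\cC .
\end{equation}

Assume now that $\ell>0$ for $t<0$ and $\ell(0)=0$. We attach an asymptotically flat exterior. Put
\[
z=\frac1R,\qquad M=R^{n-1}\mu,\qquad\hat\eta=R^n\eta,\qquad q_\pm=\theta\pm\frac{\sqrt k}\gamma\ln(R^{n+2}\rho).
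\]
Then $\theta$ and $\hat\eta>0$ are smooth functions of $q_\pm$, and $h=1-z^{n-1}M$. Equations (\ref{riem}) and (\ref{bondi}) become
\begin{gather}
\partial_uq_\pm-z^2Nh\,\frac{v\pm\sqrt k}{(1-v)(1\mp\sqrt k)}\,\partial_zq_\pm
=-zNh\,\frac{b\pm\sqrt k\,va\mp\sqrt k\,(n+2)(v\pm\sqrt k)/\gamma}{(1-v)(1\mp\sqrt k)},\label{q}\\
\partial_zM=-\hat\eta\,e^{-\theta}(\cosh\theta-k\sinh\theta),\qquad
\partial_z\ln N=-\frac{\gamma z^{n-1}\hat\eta\,e^{-2\theta}}{2h}.\label{MN}
\end{gather}
As long as $h>0$, all coefficients are smooth up to $z=0$. We thus have a regular problem on a compact interval of $z$.

Let $R_j=jR_0/4$ for $j=1,2,3$. On the line $R=R_2$, prescribe the values of $M$ and $N$ given by Theorem 1. On $u=0$, prescribe the values of $q_\pm$ given by Theorem 1 for $R_1\le R\le R_3$, and extend them smoothly up to $z=0$. In this extension keep $\theta$ bounded, and lower $\hat\eta$ to a small positive constant within a short interval. By (\ref{MN}), the increase of $M$ beyond $R_3$ can be made as small as we wish. Since $M<R_3^{n-1}$ at $R_3$, we can arrange that $h$ has a positive lower bound on $u=0$.

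Given $q_\pm(u,\cdot)$, equations (\ref{MN}) determine $M$ and $N$ by two quadratures from $R=R_2$. For small $|u|$, and $q_\pm$ uniformly close to the data, $h$ stays away from zero. The map $q_\pm\mapsto(M,N)$ then preserves $C^j$ bounds in $z$ and is Lipschitz in the supremum norm. These are the properties of the coefficients used in the iteration along characteristics [22]. The speeds in (\ref{q}) vanish at $z=0$, so no boundary condition is needed there. For a sufficiently large $c_1$ and a sufficiently small $u_0>0$, the iteration gives a smooth solution with $h>0$ on
\[
|u|\le u_0,\qquad 0\le z\le R_1^{-1}-c_1|u| .
\]
The smaller trapezoid $R_3^{-1}+c_1|u|\le z\le R_1^{-1}-c_1|u|$ contains the line $R=R_2$ in its interior if $u_0$ is small. On it, the same supremum estimate shows that the new solution coincides with that of Theorem 1. The two solutions therefore join smoothly at $R=R_2$. In particular $\cC=0$ there, and by (\ref{prop2}) $\cC=0$ everywhere.

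We have obtained a solution of all the field equations for $|u|\le u_0$ and all $R$. The functions $M$, $N>0$ and $R^{n+2}\rho$ are smooth in $(u,1/R)$ up to $1/R=0$, and $N=N_\infty(u)+O(R^{-n})$. So the space-time is asymptotically flat at null infinity, with finite Bondi mass and Bondi time $\int N_\infty du$. The cone $u=-u_0$ has its vertex at a regular centre and carries smooth data. The ray $u=0$ runs from the singularity to null infinity.

We also verify the definition of a naked singularity given in [23] and used in [10]. It requires that, in the maximal globally hyperbolic development, ingoing null geodesics leaving the initial cone arbitrarily far out have uniformly bounded affine length. They are normalised against the affine generator $N^{-1}\partial_R$ of the cone, which here means $\dot u=1$ initially. Along such a geodesic
\[
\frac{dR}{du}=-\frac{Nh}2,\qquad \frac d{du}\ln(N\dot u)=\frac12\partial_R(Nh).
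\]
Both right sides are bounded for large $R$. The geodesic therefore reaches $u=0$ within an affine length that is bounded independently of its starting point.

It cannot be continued to $u=0$ in any globally hyperbolic development of the data. The causal past of the end point would contain the centre for all $-u_0\le t<0$, where $\rho$ is unbounded. But the part of this past that lies to the future of the initial cone would have to be compact. We have proved the following theorem.

\begin{theorem}
Every singular point of the solutions in Theorem 1 is the past end point of an outgoing radial null geodesic. Suppose that $\ell>0$ for $t<0$ and $\ell(0)=0$. Then the region $|u|\le u_0$, $R\le R_0/2$ is part of an asymptotically flat solution with no trapped sphere of symmetry, which evolves from smooth data on a complete outgoing null cone. A light ray from the first singular point reaches null infinity, and the maximal globally hyperbolic development of the data has an incomplete future null infinity.
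\end{theorem}

\subsection{Strength of the naked singularity}

By the criterion of Clarke and Kr\'olak [24], a singularity is strong in the sense of Tipler [25] along a causal geodesic with tangent $\xi$ if
\[
\liminf_{\lambda\to0}\lambda^2\,{\rm Ric}(\xi,\xi)>0 ,
\]
where the affine parameter $\lambda$ vanishes at the singularity.

Consider first the outgoing ray with $u\in Z$. By (\ref{adm}) and (\ref{ray}), $\ell/R\to0$ along it as $R\to0$, so $(\eta,\theta,\mu)\to(\eta_*,0,\mu_*)$. From (\ref{bondi}),
\[
\cL\ln N\to\frac{\gamma\eta_*}{2h_*}=1-\epsilon .
\]
The affine tangent is $\xi=N^{-1}\partial_R$, so $\lambda=\int_0^RN\,dR'$, and l'H\^opital's rule gives $RN/\lambda\to2-\epsilon$. The Einstein equations give
\[
{\rm Ric}(\xi,\xi)=\frac{\gamma\rho e^{-2\theta}}{N^2h}=\frac{n\,\cL\ln N}{R^2N^2}.
\]
Hence $\lambda^2{\rm Ric}(\xi,\xi)\to n(1-\epsilon)/(2-\epsilon)^2$.

Next consider the central world line, with $\ell>0$ for $t<0$ and $\ell(0)=0$. The proper time remaining before the singularity is $\tau=c_0\int_t^0\ell^{1-\epsilon}dt'$. Since $\ell^\delta$ is Lipschitz, it stays above half its value at $t$ for a time at least $c\,\ell(t)^\delta$. Thus $\tau\ge c_\delta\ell^{1-\epsilon+\delta}$ for every $\delta>0$, and so $\tau^2\rho=\tau^2\ell^{-2}\to\infty$. Here ${\rm Ric}(U,U)=[n-1+(n+1)k]\rho/n$. If $\ell$ is non-increasing for $t<0$, we also have $\tau\le C\ell^{1-\epsilon}$ near $t=0$. Using $1-\epsilon=2(\gamma-1)/\gamma$, we obtain the last theorem.

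\begin{theorem}
Along each outgoing radial null geodesic from a singular point,
\[
\lim_{\lambda\to0}\lambda^2\,{\rm Ric}(\xi,\xi)=\frac{2n\gamma(\gamma-1)}{(3\gamma-2)^2}>0 .
\]
If $\ell>0$ for $t<0$ and $\ell(0)=0$, then $\tau^2{\rm Ric}(U,U)\to\infty$ along the centre. The singularity is therefore strong along both geodesics. If in addition $\ell$ is non-increasing for $t<0$, then $\rho(t,0)=\tau^{-\gamma/(\gamma-1)+o(1)}$.
\end{theorem}

\section{Discussions and Concluding Remarks}

We have shown that a perfect fluid with $p=(\gamma-1)\rho$, $1<\gamma<2$, can collapse from smooth data to a strong, globally naked singularity in every dimension $D\ge4$. The data are smooth at the centre, so they have no first order terms there. The criterion $n+\gamma>4$ of [7] therefore has no counterpart for such a fluid. Neither does the critical dimension $D=6$ of marginally bound dust.

The dimension and the equation of state affect only the quantitative features of these solutions, and not through the sum $n+\gamma$. The compactness $\mu_*$ and the limit in Theorem 3 depend on $n$ and $\gamma$ separately, while the exponent $\gamma/(\gamma-1)$ does not depend on $n$. The static stars do change their behaviour near $D=11$, where their approach to $W_*$ stops oscillating [21]. This plays no role here, because Lemma 1 uses only the signs of the real parts of the eigenvalues.

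The solutions also differ in kind from the self-similar ones of [8--13]. Those have $\tau^2\rho$ constant at the centre, whereas here $\tau^2\rho\to\infty$ and a free function of time is available. Choosing $\ell=0$ for $t\ge0$ produces the static singular sphere in finite time. Choosing $\ell=e^{-1/|t|}$ produces a single singular point, after which the centre is regular again. In both cases the part beyond $u=0$ is a smooth extension across a Cauchy horizon.

The density in Theorem 1 has a positive lower bound, and the rescaling $g\to L^2g$, $\rho\to L^{-2}\rho$ makes this bound as large as we like. So locally naked singularities also occur for any equation of state that has the above linear form only at high density.

The method does not cover $\gamma\le1$ or the stiff case $\gamma=2$. The solutions are spherically symmetric and specially prepared, and we make no claim that they are stable. They rule out censorship for all smooth data in any dimension, but they leave open the conjecture for generic data.

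\bigskip
\noindent{\bf References:}

\noindent
[1] S. W. Hawking and G. F. R. Ellis, \textit{The Large Scale Structure of Space-Time} (Cambridge University Press, 1973).\\{}
[2] R. Penrose, \textit{Riv. Nuovo Cim.} \textbf{1} 252 (1969).\\{}
[3] D. Christodoulou, \textit{Commun. Math. Phys.} \textbf{93} 171 (1984).\\{}
[4] A. Banerjee, U. Debnath and S. Chakraborty, \textit{Int. J. Mod. Phys. D} \textbf{12} 1255 (2003).\\{}
[5] R. Goswami and P. S. Joshi, \textit{Phys. Rev. D} \textbf{69} 104002 (2004).\\{}
[6] N. Dadhich, S. G. Ghosh and D. W. Deshkar, \textit{Int. J. Mod. Phys. A} \textbf{20} 1495 (2005).\\{}
[7] S. Chakraborty, S. Chakraborty and U. Debnath, \textit{Quasi-spherical gravitational collapse in higher dimension and the effect of equation of state}, arXiv preprint (September 2007).\\{}
[8] A. Ori and T. Piran, \textit{Phys. Rev. D} \textbf{42} 1068 (1990).\\{}
[9] T. Foglizzo and R. N. Henriksen, \textit{Phys. Rev. D} \textbf{48} 4645 (1993).\\{}
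[10] Y. Guo, M. Had\v zi\'c and J. Jang, \textit{Ann. PDE} \textbf{9} 4 (2023), arXiv:2112.10826.\\{}
[11] L. \'Alvarez-Gaum\'e, C. G\'omez, A. Sabio Vera, A. Tavanfar and M. A. V\'azquez-Mozo, arXiv:0804.1464.\\{}
[12] C. R. Clark and G. L. Pimentel, \textit{A guide to the critical collapse of a perfect fluid}, arXiv:2612.11898.\\{}
[13] C. R. Clark and G. L. Pimentel, \textit{To infinity and beyond: the perfect fluid critical spacetime}, arXiv:2612.11914.\\{}
[14] R. Giamb\`o, F. Giannoni, G. Magli and P. Piccione, gr-qc/0303043; S. G. Ghosh and D. W. Deshkar, gr-qc/0304075; R. Goswami and P. S. Joshi, gr-qc/0406052.\\{}
[15] R. Goswami, P. S. Joshi, C. Vaz and L. Witten, gr-qc/0410041.\\{}
[16] P. S. Joshi, D. Malafarina and R. Narayan, \textit{Class. Quantum Grav.} \textbf{28} 235018 (2011).\\{}
[17] J. Krieger, W. Schlag and D. Tataru, \textit{Invent. Math.} \textbf{171} 543 (2008); F. Merle, P. Rapha\"el and I. Rodnianski, arXiv:1407.1415; C. Collot, \textit{Mem. Amer. Math. Soc.} \textbf{252} (2018).\\{}
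[18] E. Sandine, arXiv:2310.18870.\\{}
[19] T. Li, \textit{Controllability and Observability for Quasilinear Hyperbolic Systems} (AIMS, 2010).\\{}
[20] S. Kichenassamy and A. D. Rendall, \textit{Class. Quantum Grav.} \textbf{15} 1339 (1998); A. D. Rendall, \textit{Class. Quantum Grav.} \textbf{17} 3305 (2000).\\{}
[21] R. C. Tolman, \textit{Phys. Rev.} \textbf{55} 364 (1939); C. B. Collins, \textit{J. Math. Phys.} \textbf{26} 2268 (1985); P. H. Chavanis, \textit{Astron. Astrophys.} \textbf{483} 673 (2008); V. Vaganov, arXiv:0707.0864.\\{}
[22] A. Douglis, \textit{Commun. Pure Appl. Math.} \textbf{5} 119 (1952); L. H\"ormander, \textit{Lectures on Nonlinear Hyperbolic Differential Equations} (Springer, 1997), Ch. 4.\\{}
[23] I. Rodnianski and Y. Shlapentokh-Rothman, \textit{Ann. of Math.} \textbf{198} 231 (2023), Definition 1.1.\\{}
[24] C. J. S. Clarke and A. Kr\'olak, \textit{J. Geom. Phys.} \textbf{2} 127 (1985).\\{}
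[25] F. J. Tipler, \textit{Phys. Lett. A} \textbf{64} 8 (1977).

\end{document}
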